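\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\dG}{d\Gamma}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Decoherence for a heavy particle in a Fermi sea]{Decoherence for a heavy particle in a Fermi sea: proof of the Nozi\`eres--De Dominicis law}
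\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\sc Abstract.} {\footnotesize
We determine how a heavy quantum particle loses coherence in an ideal gas of light fermions at positive density and low temperature.

For small mass ratio, and almost up to the recoil time, the gas multiplies the density matrix of the heavy particle by a Fredholm determinant. We prove that the modulus of this determinant behaves like $c\,[(\beta/\pi)\sinh(\pi t/\beta)]^{-\gamma}$. The exponent $\gamma$ is given by the eigenphases of the relative scattering matrix on the Fermi surface, which are assumed different from $\pi$. At zero temperature decoherence is therefore a power law. The result is non-perturbative and holds in every dimension. It contains the Nozi\`eres--De Dominicis law for the survival probability of a Fermi sea perturbed by a potential.

We give a necessary and sufficient condition for $c>0$. We verify it at every separation, for all coupling constants outside a discrete set, for repulsive potentials on the line and for repulsive potentials in $\RR^3$ whose range is below a quarter of the Fermi wavelength.}

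\section{Introduction}

The experiment considered in this paper is the following. A heavy particle is prepared in a superposition of localized bumps. At time zero it starts to interact with infinitely many light fermions, which are in equilibrium at inverse temperature $\beta\le\infty$. The gas gradually records the position of the particle, and the bumps lose their ability to interfere. We want the exact law of this loss.

In units adapted to the light particles, the Hamiltonian is
\begin{equation}\label{ham}
\mathbb H_\eps=-\eps\Delta_X+\sum_j\bigl(-\Delta_{x_j}+V(x_j-X)\bigr),
\end{equation}
where $X\in\RR^d$ is the position of the heavy particle and $\eps\ll1$ is the mass ratio. The potential, the density and the temperature are not scaled with $\eps$.

For one light particle in the incoming state $\chi$, Adami, Hauray and Negulescu \cite{AHN}, following \cite{DFT,AFFT}, proved that the collision multiplies the kernel of the heavy particle's density operator by a \emph{collision function} $\langle S^{X'}\chi|S^X\chi\rangle$. Here $S^X$ is the scattering operator of $V(\cdot-X)$. They treat several light particles by iterating this rule. Such an iteration underlies the exponential decoherence of Joos and Zeh \cite{JZ,HS}. It cannot describe a degenerate gas, in which the light particles cannot be treated one at a time.

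We do three things. First, we derive from \eqref{ham} the collision function $I_\beta(t;X,X')$ of the whole gas (Theorem \ref{thm:heavy}). Second, and this is the main result, we prove that for large $t$ and $\beta$, with $t=o(\beta^2)$,
\begin{equation}\label{law}
|I_\beta(t;X,X')|=(c+o(1))\Bigl(\frac\beta\pi\sinh\frac{\pi t}\beta\Bigr)^{-\gamma},
\qquad
\gamma=\frac1{4\pi^2}\Tr\bigl|\log (S_{X'}^*S_X)\bigr|^2
\end{equation}
(Theorem \ref{thm:law}). Here $S_X$ is the scattering matrix at the Fermi energy, and $-1$ is assumed not to be an eigenvalue of $S_{X'}^*S_X$. Formula \eqref{law} gives the power law $t^{-\gamma}$ at zero temperature, the decoherence rate $\pi\gamma/\beta$ for $t\gg\beta$, and the crossover between them. Third, we characterize the case $c>0$ and establish it at arbitrarily strong coupling in several natural situations (Theorem \ref{thm:pos}).

Formula \eqref{law} is an old prediction. Anderson \cite{And} discovered that a local potential makes the Fermi sea orthogonal to the unperturbed one. Nozi\`eres and De Dominicis \cite{ND} found the corresponding power law in time, and Yuval and Anderson \cite{YA} its form at positive temperature. The problem with two positions arose in Kondo's work on heavy particles in metals \cite{Kon}. The exponent for non-commuting scattering matrices is due to Yamada, Yosida and collaborators \cite{YY,YST}; see also \cite{MAB}. These derivations are not rigorous. Typically they replace the propagator by its long-time form and insert a short-time cutoff by hand.

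The rigorous literature on Schr\"odinger operators concerns the static problem, namely the overlap of two ground states. Power-law upper bounds were proved in \cite{KOS,GKM}. The upper bound with an exponent given by the eigenphases is due to Gebert, K\"uttler, M\"uller and Otte \cite{GKMO}, and Frank and Pushnitski \cite{FP} gave an infinite-volume version. An exact static exponent was obtained for a point interaction in \cite{Geb}. On the side of effective models, the asymptotics of determinants whose scalar or matrix symbol has a jump is known \cite{BW,BC,BEV}. To our knowledge, the time-dependent law had not been proved for Schr\"odinger operators with general potentials, even at zero temperature. We obtain it with a limiting prefactor, with infinitely many scattering channels, and without any symmetry of the potentials.

The proof compares the operator that creates particle--hole pairs with the same operator in a solvable model. The Hilbert--Schmidt norms of both diverge with $t$. The key estimate is that the difference of their squares stays bounded in trace norm, and splits into two fixed operators, one for each end of the time interval. The solvable model is the bosonization of Schotte and Schotte \cite{SS}, which we evaluate by a formula of Widom \cite{Wid}. Factorizing a determinant by means of two strong limits is a device from Toeplitz theory \cite{Wid,BW}. The link between differences of spectral projections and the scattering matrix goes back to Pushnitski \cite{Push}.

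The limits of the result are as follows. We exclude bound states and times beyond the recoil time. For a general pair of potentials we do not compute the phase of the determinant. When $c=0$ we prove that the decay is faster than in \eqref{law}, but we do not find its rate.

Section \ref{sec:pre} fixes the setting and Section \ref{sec:res} states the results. Section \ref{sec:exp} studies the relative scattering matrix and computes $\gamma$ in examples. The main proofs are in Section \ref{sec:proofs}, and the solvable model is treated in the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}\mbox{}

\smallskip\noindent\textbullet\ The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. The corresponding ideals are $\cL^1$ and $\cL^2$. For a projection $\Pi$ we write $\Pi^\perp=1-\Pi$. Constants $C$ do not depend on $t$, $\beta$ or $\eps$.

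\smallskip\noindent\textbullet\ We set $p=-i\nabla$ and $H_0=p^2$ on $L^2(\RR^d)$, $d\ge1$. The Fermi energy $\mu=k_F^2>0$ is fixed. For $1\le\beta\le\infty$ let
\[
n(E)=\frac1{1+e^{\beta(E-\mu)}},\qquad n=n(H_0),\qquad P=\mathbf 1(H_0<\mu),\qquad
\Lambda_\beta(t)=\frac\beta\pi\sinh\frac{\pi t}\beta .
\]
For $\beta=\infty$ this means $n=P$ and $\Lambda_\infty(t)=t$.

\smallskip\noindent\textbullet\ We consider two Hamiltonians $H_j=H_0+V_j$, $j=1,2$. The characteristic function of a ball containing the supports of $V_1$ and $V_2$ is denoted by $v$, and $g_j(s)=ve^{-isH_j}v$.

\smallskip\noindent\textbullet\ Let $\fn=L^2(\mathbb S^{d-1})$. The map $f\mapsto 2^{-1/2}E^{(d-2)/4}\widehat f(\sqrt E\,\cdot)$ identifies $L^2(\RR^d)$ with $L^2((0,\infty),dE;\fn)$, and $H_0$ with multiplication by $E$. We regard this space as a subspace of $\cK=L^2(\RR,dE;\fn)$. On the added negative energies, $H_0$, $H_1$ and $H_2$ all act as multiplication by $E$, and $v=0$.

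\smallskip\noindent\textbullet\ The operator $a_0(E):\fn\to L^2(\RR^d)$ is defined by $a_0(E)^*f=(vf)(E)$, with $a_0(E)=0$ for $E\le0$. It is Hilbert--Schmidt, and $\|a_0(E)\|_2^2=CE^{d/2-1}$ for $E>0$.

\smallskip\noindent\textbullet\ The wave operators are $\Omega_j^\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH_j}e^{-itH_0}$. We shall need the projections
\[
P_j=\mathbf 1(H_j<\mu)=\Omega_j^\pm P\,\Omega_j^{\pm*},\qquad P_j^\out=\Omega_j^{+*}P\,\Omega_j^+ .
\]
The first is the Fermi sea of $H_j$. The second describes the wave front sent out when $V_j$ is switched on.

\subsection{Assumptions}
\begin{itemize}
\item[(H1)] The potentials $V_j$ are real, bounded and compactly supported.
\item[(H2)] For each $j$, either $V_j=0$ or $\int_\RR\|g_j(s)\|\,ds<\infty$.
\end{itemize}
Under (H1), assumption (H2) holds if $H_j$ has no eigenvalue and no zero-energy resonance. Indeed $\|g_j(s)\|$ is then $O(|s|^{-3/2})$ for $d=1$, $O(|s|^{-1}\log^{-2}|s|)$ for $d=2$, and $O(|s|^{-d/2})$ for $d\ge3$; see \cite{JK,Mur}. In particular, \emph{(H2) holds for every $V_j\ge0$ that satisfies (H1)}.

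We use the following standard facts of scattering theory \cite{Yaf}. The wave operators are complete and there is no singular continuous spectrum. Since (H2) excludes eigenvalues, $\Omega_j^\pm$ is unitary. The operators
\[
R_0(E)=v(H_0-E-i0)^{-1}v,\qquad v(H_j-E-i0)^{-1}v
\]
are smooth functions of $E>0$ in norm, and $R_0-R_0^*=2\pi i\,a_0a_0^*$. The scattering states, restricted to the ball, are given by
\begin{equation}\label{aj}
a_j(E)=\bigl(1+R_0(E)V_j\bigr)^{-1}a_0(E)=\bigl(1-v(H_j-E-i0)^{-1}V_j\bigr)a_0(E),
\end{equation}
which is a smooth function of $E>0$ with values in $\cL^2$. The scattering matrix at the Fermi energy is the unitary operator on $\fn$
\[
S_j=1-2\pi i\,a_0(\mu)^*V_j\,a_j(\mu).
\]

\section{Analytical results}\label{sec:res}

\begin{definition}
For a pair $V_1,V_2$ satisfying (H1)--(H2), let
\[
W_t=e^{itH_2}e^{-itH_1},\qquad D_\beta(t)=\det\bigl(1+\sqrt n\,(W_t-1)\sqrt n\bigr).
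\]
For $V_1=V(\cdot-X)$ and $V_2=V(\cdot-X')$ we write $D_\beta(t)=I_\beta(t;X,X')$, and call it the \emph{collision function of the gas}.
\end{definition}

The determinant is well defined, as shown in Section \ref{sec:ker}. It is the overlap of the two states of the gas obtained by evolving the equilibrium state with $H_1$ and with $H_2$. For $V_2=0$ and $\beta=\infty$, $|D_\infty(t)|^2$ is the survival probability of the Fermi sea.

To connect it with \eqref{ham}, let $\mathbf 1_L$ be the characteristic function of $\{|x|<L\}$. Let $\omega_L$ be the gauge-invariant quasi-free state on the fermionic Fock space with one-particle density $\sqrt n\,\mathbf 1_L\sqrt n$. It has finitely many particles, and it converges locally to the equilibrium state as $L\to\infty$. Let $\rho_{\eps,L}(t)$ be the reduced density operator of the heavy particle, for the dynamics \eqref{ham} with initial state $|\psi\rangle\langle\psi|\otimes\omega_L$.

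\begin{theorem}\label{thm:heavy}
Let $V\in C_c^\infty(\RR^d)$ be even and non-negative, and let $\psi\in H^2(\RR^d)$ be normalized. Let $\rho^a(t)$ have the kernel $\psi(X)\overline{\psi(X')}\,I_\beta(t;X,X')$. Then, for $0\le t\le\beta^2$,
\[
\limsup_{L\to\infty}\|\rho_{\eps,L}(t)-\rho^a(t)\|_1\le C\|\psi\|_{H^2}\;\eps t\,\Bigl(\log(2+t)+\frac t\beta\Bigr).
\]
\end{theorem}

At zero temperature the approximation thus holds, up to a logarithm, until the recoil time $\eps^{-1}$.

\begin{definition}
The \emph{relative scattering matrix} is $\cS=S_2^*S_1$. We write $\cS=e^{2\pi i\theta}$, where $\theta$ is self-adjoint with spectrum in $(-\frac12,\frac12]$, and we set $\gamma=\Tr\theta^2$.
\end{definition}

Since $\cS-1\in\cL^1$, the exponent $\gamma$ is finite. The following is our main result.

\begin{theorem}\label{thm:law}
Assume (H1)--(H2), and consider the limit
\begin{equation}\label{regime}
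t\to\infty,\qquad\beta\to\infty,\qquad t/\beta^2\to0,
\end{equation}
in which $\beta=\infty$ is allowed.
\begin{itemize}
\item[(i)] For every $\eta>0$ one has $|D_\beta(t)|=O(\Lambda_\beta(t)^{-\gamma+\eta})$.
\item[(ii)] If $-1$ is not an eigenvalue of $\cS$, there is $c\in[0,\infty)$, depending only on $V_1$, $V_2$ and $\mu$, such that
\[
\Lambda_\beta(t)^{\gamma}\,|D_\beta(t)|\longrightarrow c .
\]
\item[(iii)] In case (ii), $c>0$ if and only if
\begin{equation}\label{crit}
\|P_1-P_2\|<1\qquad\text{and}\qquad\|P_1^\out-P_2^\out\|<1 .
\end{equation}
\end{itemize}
\end{theorem}

The next theorem verifies \eqref{crit} for repulsive potentials. For $d\ge2$ let $z_d$ be the first positive zero of the Bessel function $Y_{d/2-1}$, so that $z_3=\pi/2$.

\begin{theorem}\label{thm:pos}
Let $V_1,V_2\ge0$ satisfy (H1), and consider the pair $\lambda V_1,\lambda V_2$ for $\lambda>0$. Let $\lambda_c\in(0,\infty]$ be the infimum of the $\lambda$ for which $-1$ is an eigenvalue of $\cS$. Then $c>0$ for all $\lambda\in(0,\lambda_c)$ outside a set with no accumulation point in $[0,\lambda_c)$. If $V_2=0$, this set is empty.

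Moreover, $\lambda_c=\infty$ in each of the following cases:
\begin{itemize}
\item[(a)] $d=1$ and $V_2$ is a translate of $V_1$;
\item[(b)] $d\ge2$ and each $V_j$ is supported in some ball of radius less than $z_d/k_F$;
\item[(c)] $V_2$ is a translate of $V_1$ by a vector of length less than $\pi/(2k_F)$.
\end{itemize}
\end{theorem}

Taking $V_2=0$ in case (b), we obtain the law of \cite{ND,YA} with no exceptional coupling.

\begin{corollary}
Let $V_1\ge0$ be bounded and supported in a ball of $\RR^3$ of radius less than $\pi/(2k_F)$, and let $V_2=0$. Let $e^{2i\delta_m}$, with $|\delta_m|<\pi/2$, be the eigenvalues of $S_1$ counted with multiplicity. Then there is $c>0$ such that, in the limit \eqref{regime},
\[
|D_\beta(t)|\sim c\,\Bigl(\frac\beta\pi\sinh\frac{\pi t}\beta\Bigr)^{-\sum_m(\delta_m/\pi)^2}.
\]
\end{corollary}

\begin{remark}
For even $V$, the reflection $x\mapsto X+X'-x$ shows that $I_\beta(t;X,X')$ is real. If $c>0$, we therefore get $I_\infty(t;X,X')\sim\pm c\,t^{-\gamma}$ with a fixed sign. The error in Theorem \ref{thm:heavy} is smaller than this quantity as long as $t^{1+\gamma}\log t\ll\eps^{-1}$.
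\end{remark}

\begin{remark}
Let $\theta_m$ be the eigenvalues of $\theta$. For $\beta\ll t\ll\beta^2$ the decoherence rate is $(\pi\beta)^{-1}\sum_m(\pi\theta_m)^2$. Counting independent collisions, with the Pauli factor $n(1-n)$, would give $(\pi\beta)^{-1}\sum_m\sin^2(\pi\theta_m)$. The two agree only for weak scattering.
\end{remark}

\section{The relative scattering matrix. Computation of $\gamma$}\label{sec:exp}

\subsection{A two-potential formula}
The following standard identity is the way $\cS$ enters the proof.

\begin{lemma}\label{lem:two}
One has $\cS-1=-2\pi i\,a_2(\mu)^*(V_1-V_2)\,a_1(\mu)$.
\end{lemma}

\begin{proof}
Let $t_j=a_0^*V_ja_j$. Insert $a_2^*=a_0^*-a_2^*V_2R_0^*$ in $a_2^*V_1a_1$, and $a_1=a_0-R_0V_1a_1$ in $a_2^*V_2a_1$. This gives
\[
a_2^*(V_1-V_2)a_1=t_1-t_2^*+a_2^*V_2(R_0-R_0^*)V_1a_1=t_1-t_2^*+2\pi i\,t_2^*t_1 .
\]
Compare with $\cS=(1+2\pi i\,t_2^*)(1-2\pi i\,t_1)$.
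\end{proof}

Translating a potential by $X$ changes its scattering matrix $S$ into
\begin{equation}\label{transl}
S_X=e^{-ik_F\omega\cdot X}\,S\,e^{ik_F\omega\cdot X},\qquad\omega\in\mathbb S^{d-1}.
\end{equation}

\subsection{One-dimensional systems}
Let $r_k$ and $t_k$ be the reflection and transmission amplitudes of $V$.

\begin{proposition}\label{prop:1d}
If $d=1$, then $-1$ is not an eigenvalue of $S_{X'}^*S_X$, and
\[
\gamma=\frac2{\pi^2}\arcsin^2\bigl(|r_{k_F}|\,|\sin k_F(X-X')|\bigr).
\]
\end{proposition}

\begin{proof}
By \eqref{transl}, as in \cite{AHN}, with $k=k_F$,
\[
S_X=\begin{pmatrix}t_k&e^{-2ikX}r_{-k}\\ e^{2ikX}r_k&t_{-k}\end{pmatrix}.
\]
Thus $\cS$ has determinant $1$ and trace $2-4|r_k|^2\sin^2k(X-X')$. Its eigenvalues are $e^{\pm2\pi i\theta_1}$, with $\sin\pi\theta_1=|r_k||\sin k(X-X')|$. Finally $|r_k|<1$, because $t_k=0$ would give a non-trivial solution of the stationary equation that vanishes on a half-line.
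\end{proof}

In one dimension the exponent is therefore always less than $\frac12$. It vanishes when the separation is a multiple of half the Fermi wavelength. At these separations and zero temperature, if $c>0$, a fixed fraction of the collision function survives as $t\to\infty$.

\subsection{Higher dimensions}

\begin{proposition}\label{prop:minus}
In cases (b) and (c) of Theorem \ref{thm:pos}, $-1$ is not an eigenvalue of $\cS$, for any $\lambda>0$.
\end{proposition}

\begin{proof}
In case (c), by \eqref{transl}, $\cS$ is unitarily equivalent to a product $u_1u_2$ of two unitary operators with strictly positive real parts. If $u_1u_2f=-f$, then $\operatorname{Re}\langle f,u_2f\rangle=-\operatorname{Re}\langle f,u_1f\rangle$. Hence $f=0$.

In case (b), we first show that the real part of the free resolvent is non-negative on a ball of radius less than $z_d/k_F$. In the sector of angular momentum $\ell$, with $\nu=\ell+d/2-1$, its kernel is
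\[
-\tfrac\pi2(rr')^{1-d/2}J_\nu(k_F\min(r,r'))\,Y_\nu(k_F\max(r,r')).
\]
The first zero of $Y_\nu$ increases with $\nu$, so $Y_\nu(k_Fr)$ does not vanish in the ball. By the Wronskian identity, $h(r)=-J_\nu(k_Fr)/Y_\nu(k_Fr)$ increases from $0$. The kernel is thus of the form $w(r)w(r')\min(h(r),h(r'))$ with $w$ real, which is positive semidefinite.

Put $u=\sqrt{\lambda V_j}$. Then $N=1+u(\operatorname{Re}R_0(\mu))u\ge1$, and the formulas of Section \ref{sec:pre} give
\[
S_j=(1-i\pi\kappa)(1+i\pi\kappa)^{-1},\qquad\kappa=a_0(\mu)^*uN^{-1}u\,a_0(\mu)\ge0 .
\]
So $\operatorname{Im}\langle f,S_jf\rangle\le0$, with equality only if $S_jf=f$. If $S_1f=-S_2f$, both imaginary parts vanish. Then $f=-f$, that is, $f=0$.
\end{proof}

As an example, let $d=3$ and keep only the $s$-wave phase shift $\delta_0$. Then $S_X-1$ has rank one, and $\cS$ acts non-trivially on a space of dimension at most two. Computing the trace as above gives
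\[
\gamma=\frac2{\pi^2}\arcsin^2\Bigl(|\sin\delta_0|\sqrt{1-j_0(k_F|X-X'|)^2}\Bigr),\qquad j_0(z)=\frac{\sin z}z .
\]
This is the formula of \cite{YST}.

\section{Proofs}\label{sec:proofs}

\subsection{Kernel estimates}\label{sec:ker}

We say that an operator $K$ defined on $\cK$ has \emph{columns} $K(E')$, which are Hilbert--Schmidt operators defined on $\fn$, if $Kf=\int K(E')f(E')\,dE'$ for compactly supported $f$. Then
\begin{equation}\label{col}
\|K\|_2^2=\int\|K(E')\|_2^2\,dE',\qquad
\|K\widetilde K^*\|_1\le\int\|K(E')\|_2\,\|\widetilde K(E')\|_2\,dE'.
\end{equation}
If $K$ takes values in $\cK$, each column is a function of $E$. Its values form the kernel $K(E,E')\in\cL^2(\fn)$.

By Duhamel's formula, $ve^{-isH_j}$ has the columns $e^{-isE}b_j(s,E)$, where
\begin{equation}\label{bj}
b_j(s,E)=\Bigl(1-i\int_0^se^{i\sigma E}g_j(\sigma)V_j\,d\sigma\Bigr)a_0(E).
\end{equation}
By (H2) and \eqref{aj},
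\begin{equation}\label{bbound}
\sup_{s\ge0}\|b_j(s,E)\|_2+\int_0^\infty\|\partial_sb_j(s,E)\|_2\,ds\le C\|a_0(E)\|_2,
\qquad \lim_{s\to\infty}b_j(s,E)=a_j(E).
\end{equation}
For a bounded function $J$ with $J=vJ$, define
\[
K_t=-i\int_0^te^{isH_2}Je^{-isH_1}\,ds .
\]
The choice $J=V_1-V_2$ gives $K_t=W_t-1$. By \eqref{bbound}, $ve^{-isH_j}\sqrt n\in\cL^2$. Hence $K_t\sqrt n\in\cL^2$ and $\sqrt nK_t\sqrt n\in\cL^1$, so $D_\beta(t)$ is well defined.

\begin{lemma}\label{lem:ker}
Let $\mathcal I=[\mu/2,3\mu/2]$. The following estimates hold uniformly in $t\ge0$.
\begin{itemize}
\item[(a)] $\|K_t(E')\|_2\le Ct\|a_0(E')\|_2$ and $\|(H_0-E')K_t(E')\|_2\le C\|a_0(E')\|_2$. Moreover, there are $q_1(E')$ and $q_2(E')$ such that, for each $E'$,
\[
\lim_{t\to\infty}\bigl\|(H_0-E')K_t(E')-q_1(E')-e^{it(H_0-E')}q_2(E')\bigr\|_2=0 .
\]
\item[(b)] For $E,E'\in\mathcal I$,
\[
\Bigl\|K_t(E,E')+i\,a_2(E)^*Ja_1(E')\int_0^te^{is(E-E')}ds\Bigr\|_2\le C .
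\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The columns are $K_t(E')=-i\int_0^te^{is(H_2-E')}Jb_1(s,E')\,ds$, which gives the first bound. Integrating by parts and writing $H_0=H_2-V_2$, we obtain
\begin{align*}
(H_0-E')K_t(E')={}&Ja_0(E')-e^{it(H_2-E')}Jb_1(t,E')+\int_0^te^{is(H_2-E')}J\,\partial_sb_1(s,E')\,ds\\
&+i\int_0^te^{-isE'}V_2\,g_2(-s)Jb_1(s,E')\,ds .
\end{align*}
By \eqref{bbound} and (H2), every term is bounded by $C\|a_0(E')\|_2$, and both integrals converge in $\cL^2$ as $t\to\infty$. Since $e^{-itH_0}e^{itH_2}\to\Omega_2^{-*}$ strongly, the second term has the stated form with $q_2=-\Omega_2^{-*}Ja_1$.

(b) The kernel is
\[
K_t(E,E')=-i\int_0^te^{is(E-E')}\,b_2(s,E)^*Jb_1(s,E')\,ds .
\]
It is therefore enough to prove
\begin{equation}\label{transient}
\sup_{E\in\mathcal I}\int_0^\infty\|b_j(s,E)-a_j(E)\|_2\,ds<\infty .
\end{equation}
We may assume $V_j\ne0$. By \eqref{bj}, $b_j-a_j=i\int_s^\infty e^{i\sigma E}g_j(\sigma)\,d\sigma\;V_ja_0(E)$. Choose $\phi\in C_c^\infty((0,\infty))$ equal to $1$ near $\mathcal I$, and insert $1=\phi(H_j)+(1-\phi(H_j))$ in $g_j$.

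The spectral density of $H_j$, sandwiched by $v$, is smooth on $(0,\infty)$. So $v\phi(H_j)e^{-i\sigma H_j}v$ decays faster than any power of $\sigma$, and its contribution to \eqref{transient} is finite.

For the other part we integrate in $\sigma$. The boundary term at infinity vanishes weakly, so
\[
i\int_s^\infty e^{i\sigma E}\,v(1-\phi(H_j))e^{-i\sigma H_j}v\,d\sigma=e^{isE}\,ve^{-isH_j}f_E(H_j)v,
\qquad f_E(z)=\frac{1-\phi(z)}{z-E}.
\]
The functions $f_E$, $E\in\mathcal I$, are bounded in $H^1(\RR)$. Hence their Fourier transforms are bounded in $L^1(\RR)$. Up to the phase $e^{isE}$, the right-hand side is thus the convolution of $g_j$ with a function bounded in $L^1$. It is integrable in $s$ by (H2).
\end{proof}

We also need two elementary bounds on the Fermi weights. From now on $y=E'-\mu$. First,
\begin{equation}\label{w1}
(1-n(E))\,n(E')\le e^{-\beta|y|/2}\qquad\text{if }|E-E'|\le|y|/2 .
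\end{equation}
Second, with $\Phi(y)=1+\min(t,|y|^{-1})+te^{-\beta|y|/2}$,
\begin{equation}\label{w2}
n(E')\int_\RR(1-n(E))\min\bigl(t,|E-E'|^{-1}\bigr)^2dE\le C\,\Phi(y).
\end{equation}
Indeed, the region $|E-E'|>|y|/2$ contributes at most $C\min(t,|y|^{-1})$. On its complement we use \eqref{w1} and $\int\min(t,|z|^{-1})^2dz=4t$.

\subsection{Proof of Theorem \ref{thm:law}}
All limits are taken in the regime \eqref{regime}. In Steps 1--5 we assume that $-1$ is not an eigenvalue of $\cS$, that is, $\|\theta\|<\frac12$.

\step{Step 1. The pair creation operator.}
For a unitary $W$, the identity $(W^*-1)(W-1)=-(W^*-1)-(W-1)$ gives
\begin{equation}\label{MM}
\bigl|1+\sqrt n(W-1)\sqrt n\bigr|^2=1-\bigl|\sqrt{1-n}\,(W-1)\sqrt n\bigr|^2,
\end{equation}
where $|M|^2=M^*M$. Therefore
\[
|D_\beta(t)|^2=\det(1-AA^*),\qquad A=\sqrt{1-n}\,(W_t-1)\sqrt n\in\cL^2 .
\]
Let $T=e^{itH_0}$. It commutes with $n$ and tends weakly to zero. Since the wave operators are unitary and $n\to P$ strongly,
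\begin{equation}\label{Alim}
A\to A':=P^\perp\Omega_2^+\Omega_1^{+*}P,\qquad T^*AT\to A'':=P^\perp\Omega_2^{-*}\Omega_1^-P .
\end{equation}
These limits hold strongly, and so do the limits of the adjoints.

\step{Step 2. The comparison operator.}
We represent $f\in\cK$ as $f(E)=(2\pi)^{-1/2}\int e^{i\tau E}\check f(\tau)\,d\tau$. Then $T$ is the translation of $\tau$ by $t$. Fix $0\le\varrho\in C_c^\infty(\RR)$ with integral one, and put
\[
m(\tau)=\int_{-\infty}^\tau\varrho,\qquad m_t(\tau)=m(\tau)-m(\tau-t)\in[0,1].
\]
Let $U_t$ be multiplication by $\exp(2\pi i\,\theta\,m_t(\tau))$, and define
\[
B=\sqrt{1-n}\,(U_t-1)\sqrt n .
\]
We need four properties of $B$.

(B1) $\|B\|\le\sin(\pi\|\theta\|)<1$. Indeed, on an eigenspace of $\theta$ with eigenvalue $\theta_m$,
\[
\operatorname{Re}\Bigl[e^{-i\pi\theta_m}\bigl(1+\sqrt n(U_t-1)\sqrt n\bigr)\Bigr]
=(1-n)\cos\pi\theta_m+\sqrt n\cos\bigl(\pi\theta_m(2m_t-1)\bigr)\sqrt n\ge\cos\pi\theta_m .
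\]
By \eqref{MM}, $1-B^*B\ge\cos^2(\pi\|\theta\|)$.

(B2) $\Lambda_\beta(t)^{2\gamma}\det(1-BB^*)$ converges to a positive number. This is Lemma \ref{lem:model} of the Appendix.

(B3) $B\to B':=P^\perp e^{2\pi i\theta m}P$ and $T^*BT\to B'':=P^\perp e^{2\pi i\theta(1-m)}P$ strongly, together with the adjoints.

(B4) The kernel of $U_t-1$ is $K^0_t(E,E')=\frac1{2\pi}\int e^{i\tau(E-E')}(U_t(\tau)-1)\,d\tau$. Outside fixed neighbourhoods of $0$ and $t$, the function $U_t-1$ equals $(\cS-1)\mathbf 1_{[0,t]}$. Hence
\begin{equation}\label{K0a}
\Bigl\|K^0_t(E,E')-\frac{\cS-1}{2\pi}\int_0^te^{is(E-E')}ds\Bigr\|_2\le C .
\end{equation}
For large $t$, an integration by parts gives
\begin{equation}\label{K0b}
(E-E')K^0_t(E,E')=h_1(E-E')+e^{it(E-E')}h_2(E-E'),
\end{equation}
where $h_1$ and $h_2$ are $\cL^2(\fn)$-valued Schwartz functions independent of $t$.

\step{Step 3. Energies near the Fermi surface.}
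Let $\chi_r=\mathbf 1(|H_0-\mu|<r)$, with $0<r\le\mu/4$. We claim that
\begin{equation}\label{near}
\limsup\,\|A\chi_rA^*-B\chi_rB^*\|_1\le C\sqrt r .
\end{equation}
Let $|y|<r$, and take $J=V_1-V_2$ in Lemma \ref{lem:ker}. By Lemma \ref{lem:ker}(a) and \eqref{K0b}, the parts of the columns $A(E')$ and $B(E')$ with $E\notin\mathcal I$ are bounded in $\cL^2$.

For $E\in\mathcal I$, Lemma \ref{lem:two} and the smoothness of $a_1,a_2$ give
\[
\Bigl\|i\,a_2(E)^*Ja_1(E')+\frac{\cS-1}{2\pi}\Bigr\|_2\le C\bigl(|E-E'|+|y|\bigr).
\]
Thus the leading terms in Lemma \ref{lem:ker}(b) and in \eqref{K0a} agree on the Fermi surface. With $M=\min(t,|E-E'|^{-1})$, we obtain
\[
\|K_t(E,E')\|_2+\|K_t^0(E,E')\|_2\le C(1+M),\qquad\|K_t(E,E')-K_t^0(E,E')\|_2\le C(1+|y|M).
\]
By \eqref{w2},
\[
\|A(E')\|_2^2+\|B(E')\|_2^2\le C\Phi(y),\qquad\|A(E')-B(E')\|_2^2\le C\bigl(1+y^2\Phi(y)\bigr).
\]
Write $A\chi_rA^*-B\chi_rB^*=(A-B)\chi_rA^*+B\chi_r(A-B)^*$. By \eqref{col}, its trace norm is at most
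\[
C\int_{-r}^r\bigl(\Phi(y)^{1/2}+|y|\Phi(y)\bigr)dy\le C\Bigl(\sqrt r+\frac{\sqrt t}\beta+\frac t{\beta^2}\Bigr).
\]
This proves \eqref{near}.

\step{Step 4. Energies away from the Fermi surface.}
We claim that, for fixed $r$,
\begin{equation}\label{far}
A\chi_r^\perp=A'\chi_r^\perp+T\,A''\chi_r^\perp\,T^*+o(1)\qquad\text{in }\cL^2,
\end{equation}
where $A'\chi_r^\perp$ and $A''\chi_r^\perp$ are Hilbert--Schmidt, and that the same holds for $B$.

We split the kernel according to the size of $|E-E'|$. By \eqref{w1}, Lemma \ref{lem:ker}(a) and \eqref{K0a}, the part with $|E-E'|\le r/2$ has squared norm at most
\[
Ct^2\int_{|y|\ge r}e^{-\beta|y|/2}\bigl(1+\|a_0(\mu+y)\|_2^2\bigr)dy\longrightarrow0,
\]
both for $A$ and for $B$.

On $|E-E'|>r/2$ we divide the expansion of Lemma \ref{lem:ker}(a) by $E-E'$. The squared norms of the resulting columns are dominated by
\[
Cr^{-2}\min(1,e^{\mu-E'})\|a_0(E')\|_2^2,
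\]
which is integrable. Also $n(E)\to\mathbf 1(E<\mu)$ almost everywhere. Dominated convergence gives
\[
A\chi_r^\perp=L_1+TL_2T^*+o(1)\qquad\text{in }\cL^2,
\]
with fixed $L_1,L_2\in\cL^2$. Taking weak limits and using \eqref{Alim}, we identify $L_1=A'\chi_r^\perp$ and $L_2=A''\chi_r^\perp$.

For $B$ we use \eqref{K0b} in the same way. The squared kernel is now dominated by a rapidly decreasing function of $E-E'$ times $\min(1,e^{E-\mu})\min(1,e^{\mu-E'})$. This is integrable on $\RR^2$.

\step{Step 5. The limit of the determinant.}
Define
\[
Z=AA^*-BB^*,\qquad Z'=A'A'^*-B'B'^*,\qquad Z''=A''A''^*-B''B''^* .
\]
The trace norm is weakly lower semicontinuous. So \eqref{near} also holds for the pairs $(A',B')$ and $(A'',B'')$. Together with Step 4, this shows that $Z',Z''\in\cL^1$.

Since $T$ tends weakly to zero, $\|L_1TL_2\|_1\to0$ for any fixed $L_1,L_2\in\cL^2$. We multiply \eqref{far} by its adjoint, subtract the corresponding identity for $B$, and add the part estimated in \eqref{near}. Letting $r\to0$, we obtain the key expansion
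\begin{equation}\label{key}
Z=Z'+TZ''T^*+o(1)\qquad\text{in }\cL^1 .
\end{equation}

By (B1), the operator $G=(1-BB^*)^{-1}$ is uniformly bounded. By (B3),
\[
G\to G'=(1-B'B'^*)^{-1},\qquad T^*GT\to G''=(1-B''B''^*)^{-1}
\]
strongly. Hence $GZ=G'Z'+TG''Z''T^*+o(1)$ in $\cL^1$. The product of the two terms on the right tends to zero in $\cL^1$, so that
\[
\frac{\det(1-AA^*)}{\det(1-BB^*)}=\det(1-GZ)\longrightarrow\det(1-G'Z')\,\det(1-G''Z'').
\]
Together with (B2), this proves (ii).

We turn to (iii). We have
\begin{equation}\label{fred}
1-A'A'^*=(1-B'B'^*)(1-G'Z'),\qquad 1-A''A''^*=(1-B''B''^*)(1-G''Z'').
\end{equation}
So $c>0$ if and only if both left-hand sides are invertible. As $A'$ and $A''$ are contractions, this means $\|A'\|<1$ and $\|A''\|<1$. By \eqref{Alim},
\[
\|A'\|=\|(P_2^\out)^\perp P_1^\out\|,\qquad\|A''\|=\|P_2^\perp P_1\| .
\]
Exchanging $V_1$ and $V_2$ changes neither $|D_\beta|$ nor $\gamma$. Thus $c>0$ also implies the two inequalities with the indices exchanged. For orthogonal projections, $\|\Pi_1-\Pi_2\|=\max(\|\Pi_2^\perp\Pi_1\|,\|\Pi_1^\perp\Pi_2\|)$. This proves (iii).

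\step{Step 6. The general upper bound.}
We now allow $-1$ to be an eigenvalue of $\cS$. For $0<\zeta<1$ put
\[
\theta_\zeta=\pi^{-1}\arcsin(\zeta\sin\pi\theta),\qquad u=e^{i\pi(\theta_\zeta-\theta)} .
\]
Then $\|\theta_\zeta\|<\frac12$ and $\zeta(\cS-1)u=e^{2\pi i\theta_\zeta}-1$. The unitary $u$ acts on $\fn$ only, so it commutes with $n$, $T$ and $\chi_r$. Steps 2--5 therefore apply with $A$ replaced by $\zeta Au$ and $\theta$ by $\theta_\zeta$. They give
\[
|D_\beta(t)|^2\le\det(1-\zeta^2AA^*)=O\bigl(\Lambda_\beta(t)^{-2\Tr\theta_\zeta^2}\bigr).
\]
Since $\Tr\theta_\zeta^2\to\gamma$ as $\zeta\to1$, (i) follows. \qed

\subsection{Proof of Theorem \ref{thm:pos}}
The statements $\lambda_c=\infty$ are Propositions \ref{prop:1d} and \ref{prop:minus}. Also $\lambda_c>0$, because $\cS\to1$ in norm as $\lambda\to0$. In this proof $H_j=H_0+\lambda V_j$.

\step{Step 1. Small coupling.}
By \eqref{aj}, $\|a_j(E)\|$ is bounded on $\mathcal I$, uniformly for small $\lambda$. By \eqref{bbound}, the columns of $v\Omega_j^-$ are the $a_j(E)$. Thus, with $\tilde f=\Omega_j^{-*}f$,
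\[
\|ve^{-s|H_j-\mu|}f\|\le C\int_{\mathcal I}e^{-s|E-\mu|}\|\tilde f(E)\|\,dE+e^{-s\mu/2}\|f\| .
\]
The Laplace transform is bounded on $L^2(0,\infty)$, so
\begin{equation}\label{lap}
\int_0^\infty\|ve^{-s|H_j-\mu|}f\|^2ds\le C\|f\|^2 .
\end{equation}
The same bound holds for $H_0$.

Let $f\in\Ran P_j$ and $f'\in\Ker P$. The function $s\mapsto\langle e^{-s(H_0-\mu)}f',e^{s(H_j-\mu)}f\rangle$ tends to zero as $s\to\infty$. Its derivative is
\[
\lambda\,\bigl\langle ve^{-s|H_0-\mu|}f',\,V_j\,ve^{-s|H_j-\mu|}f\bigr\rangle .
\]
By \eqref{lap}, $|\langle f',f\rangle|\le C\lambda\|f\|\|f'\|$. The same argument applies with $H_0$ and $H_j$ exchanged. Hence
\[
\|P_j^\out-P\|=\|P_j-P\|\le C\lambda,
\]
and \eqref{crit} holds for small $\lambda$.

\step{Step 2. Analytic continuation.}
Fix $\lambda_0>0$. Let $H=H_0+\lambda_0V_j$ with $V_j\ne0$, and let $g(s)=ve^{-isH}v$. By (H2) and a $TT^*$ argument,
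\begin{equation}\label{smooth}
\int_\RR\|ve^{-isH}f\|^2ds\le\|g\|_{L^1}\|f\|^2 .
\end{equation}
By \eqref{smooth} and Young's inequality, the $k$-th term of the Dyson series of $e^{itH_j}e^{-itH}$ has norm at most
\[
\bigl(|\lambda-\lambda_0|\,\|V_j\|_\infty\|g\|_{L^1}\bigr)^k,
\]
uniformly in $t$. This is Kato's argument \cite{Kato}. By the chain rule for wave operators, $\Omega_j^\pm$ is real-analytic in $\lambda>0$ in operator norm.

Hence $1-A'A'^*$ and $1-A''A''^*$ are real-analytic in $\lambda$. By \eqref{fred} they are Fredholm of index zero on $(0,\lambda_c)$, and by Step 1 they are invertible for small $\lambda$. The analytic Fredholm theorem shows that they are invertible outside a set with no accumulation point in $[0,\lambda_c)$.

\step{Step 3. The case $V_2=0$.}
Here $\|A''\|=\|P^\perp P_1\|$ and $\|A'\|=\|P_1^\perp P\|$, and the same equalities hold for the essential norms. By \eqref{fred} and (B1), these essential norms are less than one for $\lambda<\lambda_c$. So $(P,P_1)$ is a Fredholm pair of projections, and it depends continuously on $\lambda$ in norm. Its index
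\[
\dim(\Ran P\cap\Ker P_1)-\dim(\Ker P\cap\Ran P_1)
\]
is therefore constant \cite{ASS}, and it is zero by Step 1.

A non-zero $f\in\Ker P\cap\Ran P_1$ would satisfy
\[
\mu\|f\|^2<\langle f,H_0f\rangle\le\langle f,H_1f\rangle\le\mu\|f\|^2,
\]
which is impossible. Both intersections are thus trivial. As the essential norms are less than one, $\|A'\|<1$ and $\|A''\|<1$. \qed

\subsection{Proof of Theorem \ref{thm:heavy}}
We may assume $V\ne0$. We denote second quantization by $\Gamma$ and $\dG$.

\step{Step 1. The infinitely heavy particle.}
Let $H_X=H_0+V(\cdot-X)$, and let $\Xi_L$ be a purification of $\omega_L$. For $\eps=0$ the solution is
\[
\Psi_0(t,X)=\psi(X)\,\Gamma(e^{-itH_X})\,\Xi_L .
\]
A quasi-free state of density $\nu$ satisfies $\omega(\Gamma(W))=\det(1+\nu(W-1))$. So $\rho_{0,L}(t)$ has the kernel
\[
\psi(X)\overline{\psi(X')}\,\det\bigl(1+\mathbf 1_L\sqrt n\,(W_t-1)\sqrt n\bigr).
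\]
The determinant is bounded by one and tends to $I_\beta(t;X,X')$. Hence $\rho_{0,L}(t)\to\rho^a(t)$ in $\cL^2$.

These density operators all have position density $|\psi|^2$. By the bounds of Step 2, their kinetic energies are bounded in $L$. They therefore form a relatively compact subset of $\cL^1$, and the convergence holds in $\cL^1$.

Duhamel's formula, applied in each sector of fixed particle number, gives
\begin{equation}\label{duh}
\|\rho_{\eps,L}(t)-\rho_{0,L}(t)\|_1\le2\eps\int_0^t\|\Delta_X\Psi_0(s)\|\,ds .
\end{equation}

\step{Step 2. The momentum transferred by the gas.}
For $l=1,\dots,d$ define the self-adjoint operators
\[
Q_l=-\int_0^se^{i\sigma H_X}(\partial_lV)(\cdot-X)\,e^{-i\sigma H_X}d\sigma,\qquad
Q_l'=\partial_{X_l}Q_l=-i[p_l,Q_l].
\]
Then
\begin{equation}\label{lapl}
\Delta_X\Psi_0=\Gamma(e^{-isH_X})\Bigl[\Delta\psi-\sum_l\Bigl(2i\,\partial_l\psi\;\dG(Q_l)+\psi\,\dG(Q_l)^2+i\psi\,\dG(Q_l')\Bigr)\Bigr]\Xi_L .
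\end{equation}

In a quasi-free state of density $\nu$, the operator $\dG(Q)$ has mean $\bar q=\Tr\nu Q$ and variance $w^2=\Tr\nu Q(1-\nu)Q$. Moreover,
\begin{equation}\label{four}
\|\dG(Q)^2\Xi_L\|\le C\bigl(\bar q^2+w^2+\|Q\|w\bigr).
\end{equation}
To see this, use the particle--hole representation in which $\Xi_L$ is the vacuum. The operator $\dG(Q)-\bar q$ maps the vacuum to a vector of norm $w$ with two excitations. On such vectors its norm is at most $C(w+\|Q\|)$.

Up to a constant factor, $Q_l$ is the operator $K_s$ of Lemma \ref{lem:ker}, with $H_1=H_2=H_X$ and $J=(\partial_lV)(\cdot-X)$. It follows that $Q\sqrt n\in\cL^2$ and $\sqrt nQ\sqrt n\in\cL^1$ for $Q=Q_l$ and $Q=Q_l'$, with norms independent of $X$. Thus $\bar q$ and $w$ are bounded uniformly in $L$, $X$ and $s\le t$. As $L\to\infty$,
\[
\bar q\to\Tr\sqrt nQ\sqrt n,\qquad w\to\|\sqrt{1-n}\,Q\sqrt n\|_2 .
\]
The limiting mean vanishes for $Q_l$ by the reflection $x\mapsto2X-x$. It vanishes for $Q_l'$ because $p_l$ commutes with $n$. By \eqref{smooth}, $\|Q_l\|\le C$.

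\step{Step 3. The variance.}
We claim that, for $s\le\beta^2$,
\begin{equation}\label{var}
\bigl\|(1+H_0)^{1/2}\sqrt{1-n}\;Q_l\sqrt n\,(1+H_0)^{1/2}\bigr\|_2^2\le C\Bigl(\log(2+s)+\frac s\beta\Bigr).
\end{equation}
For $|y|<\mu/4$, Lemma \ref{lem:ker} and \eqref{w2} bound the squared norm of the column by $C\Phi(y)$, with $s$ in place of $t$. The integral of this function gives the right-hand side of \eqref{var}.

For $|y|\ge\mu/4$, Lemma \ref{lem:ker}(a) and \eqref{w1} bound it by
\[
C(1+E')^2\,\|a_0(E')\|_2^2\,\bigl(n(E')+s^2e^{-\beta|y|/2}\bigr).
\]
The integral of this function is bounded for $\beta\ge1$ and $s\le\beta^2$. This proves \eqref{var}.

Estimate \eqref{var} controls the limiting variances of both $Q_l$ and $Q_l'$. By \eqref{lapl}, \eqref{four} and dominated convergence,
\[
\limsup_{L\to\infty}\|\Delta_X\Psi_0(s)\|\le C\|\psi\|_{H^2}\Bigl(\log(2+s)+\frac s\beta\Bigr).
\]
Inserting this in \eqref{duh} concludes the proof. \qed

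\section{Appendix}

\subsection{The determinant of the comparison operator}
We use the following formula of Widom \cite{Wid}. If $\Pi$ is the Hardy projection on the circle and $f$ is a smooth real function, then
\begin{equation}\label{widom}
\det\bigl(1-|\Pi^\perp e^{if}\Pi|^2\bigr)=\exp\bigl(-\|\Pi^\perp f\,\Pi\|_2^2\bigr).
\end{equation}
By the Cayley transform, it also holds for the Hardy projections on the line and $f\in C_c^\infty(\RR)$.

\begin{lemma}\label{lem:model}
The operator $B$ is Hilbert--Schmidt, and
\begin{equation}\label{exact}
\det(1-BB^*)=\exp\Bigl(-2\gamma\int_0^\infty|\widehat\varrho(z)|^2(1-\cos zt)\coth\frac{\beta z}2\;\frac{dz}z\Bigr),
\end{equation}
where $\widehat\varrho(z)=\int e^{iz\tau}\varrho(\tau)\,d\tau$. As $t\to\infty$ and $\beta\to\infty$, the integral equals $\log\Lambda_\beta(t)+c_\varrho+o(1)$ for some constant $c_\varrho$.
\end{lemma}

\begin{proof}
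We diagonalize $\theta$ and work in one channel, with $f=2\pi\theta_m\,m_t$. Conjugating by $e^{i\mu\tau}$, we may take $\mu=0$. We first show that
\begin{equation}\label{gauss}
\det\bigl(1-|\sqrt{1-n}\,(e^{if}-1)\sqrt n|^2\bigr)=\exp\bigl(-\|\sqrt{1-n}\,f\sqrt n\|_2^2\bigr).
\end{equation}
For $\beta=\infty$ this is \eqref{widom}.

For $\beta<\infty$ we use the familiar exponential map. In the variable $\tau$, the operator $n$ has the kernel
\[
\frac12\delta(\tau-\tau')+\frac i{2\beta}\,\mathrm{p.v.}\,\frac1{\sinh(\pi(\tau-\tau')/\beta)} .
\]
The unitary change of variable $\xi=e^{2\pi\tau/\beta}$ turns it into
\[
\frac12\delta(\xi-\xi')+\frac i{2\pi}\,\mathrm{p.v.}\,\frac1{\xi-\xi'},\qquad\xi,\xi'>0 .
\]
Thus $n=\iota^*\Pi\iota$, where $\Pi$ is a Hardy projection on the line and $\iota:L^2(0,\infty)\to L^2(\RR)$ is the inclusion. Polar decomposition gives $\Pi\iota=u_1\sqrt n$ and $\Pi^\perp\iota=u_2\sqrt{1-n}$, with isometries $u_1$ and $u_2$. Hence, for $F=f$ or $F=e^{if}-1$,
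\[
\Pi^\perp(\iota F\iota^*)\Pi=u_2\sqrt{1-n}\,F\sqrt n\,u_1^* .
\]
The function $f$, extended by zero to $\xi\le0$, belongs to $C_c^\infty(\RR)$. So \eqref{widom} gives \eqref{gauss}.

Next, $\int(1-n(E+z))\,n(E)\,dE=z/(1-e^{-\beta z})$. With $\widehat f(z)=\int e^{iz\tau}f(\tau)\,d\tau$, this gives
\[
\|\sqrt{1-n}\,f\sqrt n\|_2^2=\frac1{4\pi^2}\int_0^\infty z\coth\frac{\beta z}2\,|\widehat f(z)|^2dz,
\qquad|\widehat f(z)|^2=8\pi^2\theta_m^2|\widehat\varrho(z)|^2\,\frac{1-\cos zt}{z^2}.
\]
The product of \eqref{gauss} over the channels is \eqref{exact}. This product is positive, which also shows that $B\in\cL^2$.

Finally we write $\coth(\beta z/2)=1+2\sum_{k\ge1}e^{-k\beta z}$. The term $1$ contributes $\log t+c_\varrho+o(1)$ to the integral in \eqref{exact}. In the remaining terms we may replace $|\widehat\varrho(z)|^2=1+O(z^2)$ by $1$, with an error $O(\beta^{-2})$ that is uniform in $t$. They then contribute
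\[
\sum_{k\ge1}\log\Bigl(1+\frac{t^2}{k^2\beta^2}\Bigr)=\log\frac{\sinh(\pi t/\beta)}{\pi t/\beta}.\qedhere
\]
\end{proof}

\end{document}
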